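\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\WW}{\mathcal{W}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title{Finite avalanches in the stationary state\\ of activated random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study symmetric activated random walks in a large box of $\Z^d$, in the stationary state of the driven-dissipative dynamics. In every dimension and for every finite sleep rate, the size of the avalanche caused by one added walk is tight as the box grows. In every infinite-volume limit, avalanches are almost surely finite, preserve the state, and have infinite mean size.
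\end{abstract}

\section{Introduction}

Activated random walks are particles on $\Z^d$, called walks below, each of them either active or asleep. An active walk jumps at rate one to a uniformly chosen neighbor. When alone on its site, it falls asleep at rate $\lambda\in(0,\infty)$. A sleeping walk does nothing until another walk lands on it and wakes it up.

On the whole lattice, activity dies out below a critical density $\zeta_c$ and persists above it. The model is expected to find this critical point by itself, a phenomenon known as \emph{self-organized criticality}. Take a finite set $V$, discard the walks that leave it, and add one active walk whenever all the others are asleep. The activity caused by one addition is an \emph{avalanche}. The resulting Markov chain has a stationary law $\pi_V$ on $\{0,1\}^V$. If this state is critical, avalanches should occur at all scales, and yet a typical avalanche should not feel the size of $V$.

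The mathematical study of the model was promoted in~\cite{DRS}, see also the surveys~\cite{Rolla,LS}. For $d=1$, it was shown in~\cite{RS} that $\zeta_c>0$, in~\cite{BGH} that $\zeta_c<1$ for small $\lambda$, in~\cite{ARS} that $\zeta_c$ is then of order $\sqrt\lambda$, and in~\cite{HRR} that $\zeta_c<1$ for all $\lambda$. The last inequality now holds in all dimensions~\cite{AFG}. An exact sampling procedure for $\pi_V$ was found in~\cite{LL}, and for $d=1$ the stationary density was shown to converge to $\zeta_c$ in~\cite{HJJ,Forien}. The published results on avalanches are one-dimensional. Above $\zeta_c$ they are infinite with positive probability~\cite{Explo}. In the stationary state they reach distance $m$ with probability at least $1/m$~\cite{HJJM}, a bound improved in~\cite{JJM}. We know of no published upper bound tending to zero, in any dimension. For the Abelian sandpile, whose stationary state is described by spanning trees, finiteness of avalanches was proved in~\cite{JR} for $d\ge3$ and recently in~\cite{BR} for $d=2$.

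Our main result excludes system-wide avalanches for activated random walks in all dimensions. It is the counterpart of the absence of an infinite cluster in critical percolation.

\begin{theorem}\label{thm:main}
Let $d\ge1$ and $0<\lambda<\infty$. Sample a configuration from the stationary law of $\{1,\dots,n\}^d$, add a walk at a uniformly chosen site, and let $S_n$ be the number of jumps in the resulting avalanche. Then
\[
\lim_{s\to\infty}\ \sup_n\ \Pb(S_n>s)=0 .
\]
\end{theorem}

The statement fails for $\lambda=\infty$, where every added walk travels to the boundary.

We derive Theorem~\ref{thm:main} from a result in infinite volume. Let $G_V(x,x)$ be the expected number of visits to $x$ by a simple random walk started at $x$ and killed outside $V$. Consider finite sets $V_n$ and cubes $W_n\subseteq V_n$ such that
\begin{equation}\label{eq:bulk}
|W_n|\to\infty\qquad\text{and}\qquad \log\max_{x}G_{V_n}(x,x)=o(|W_n|).
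\end{equation}
The second condition holds if $V_n=W_n$, and it is automatic if $d\ge3$. A \emph{bulk limit} is a weak limit of $\pi_{V_n}$ seen from a uniformly chosen site of $W_n$. Bulk limits exist along subsequences and are translation invariant.

\begin{theorem}\label{thm:infinite}
Let $\mu$ be a bulk limit. Sample a sleeping configuration on $\Z^d$ from $\mu$, and add finitely many walks at prescribed sites. Then the avalanche is almost surely finite, and the final configuration has law $\mu$. If one walk is added, the expected number of jumps is infinite.
\end{theorem}

The source of the avalanche need not be random. Write $B_R=\{-R,\dots,R\}^d$.

\begin{theorem}\label{thm:fixed}
Let $d\ge3$. Under $\pi_V$, the probability that a walk added at $x$ causes a jump from a site outside $x+B_R$ tends to zero as $R\to\infty$, uniformly over finite sets $V\supseteq x+B_R$. For $d\le2$ the same holds uniformly over such sets of diameter at most $e^{\sqrt R}$.
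\end{theorem}

Our proof gives no rate of decay, so the predicted power law is not obtained here. We neither prove nor use that the bulk limit is unique.

The starting point is an exact identity, proved in \S\ref{sec:identity}. It says that the effect of an added walk is a harmonic function of its position, up to the probability of one specific event. The decomposition behind it is a form of the waves of~\cite{IKP} and of the weak stabilization of~\cite{ST}. Its role is similar to that of the two-arm bound in percolation~\cite{AKN}.

In \S\ref{sec:eigen} we show that the error term vanishes in infinite volume, which leads to the following dichotomy. Either avalanches are finite or, in a typical ergodic component where they are not, absorbing $k$ walks has probability exactly $e^{-hk}$ for some $h>0$, wherever the walks are placed. Moreover, absorbing them leaves the law of the configuration unchanged.

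The second alternative contradicts itself. It makes dense configurations so likely that they can be used to absorb walks at a cost smaller than $h$ per walk. This requires two block estimates, given in \S\ref{sec:blocks}, and is carried out in \S\ref{sec:finite}. The first estimate sharpens the union bound over the inputs of a block used in~\cite{JJM}. Splitting space into blocks which interact only through the number of walks they exchange goes back to~\cite{BGH,ARS}.

Finally, \S\ref{sec:volume} contains the proofs of Theorems~\ref{thm:main} and~\ref{thm:fixed}.

\section{Definitions and main tools}\label{sec:def}

This section sets up the site-wise construction and recalls what we need about $\pi_V$. We refer to~\cite{Rolla} for the relation with the continuous-time process. Constants $c$ and $C$ depend only on $d$ and $\lambda$.

\subsubsection*{Site-wise representation}

Let $p=\lambda/(1+\lambda)$ and $q=1-p$. Each site $x$ carries a sequence of jump instructions, which are i.i.d.\ uniform neighbors of $x$. It also carries independent \emph{coins} $\sigma_x(0),\sigma_x(1),\dots$, equal to $1$ with probability $p$ and to $0$ otherwise. The coin $\sigma_x(j)$ records whether a sleep instruction directly follows the $j$-th jump. If $x$ initially holds a sleeping walk, we set $\sigma_x(0)=1$.

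An \emph{odometer} is a finitely supported function $u:\Z^d\to\N$. Given initial numbers of walks $n(x)$, let $n_u(x)$ be the number left at $x$ after every site $z$ has executed its first $u(z)$ jump instructions. This number may be negative. The site $x$ is \emph{unstable} if $n_u(x)>\sigma_x(u(x))$. To \emph{topple} a site is to execute its next jump, and this is \emph{legal} if the site is unstable.

We use the \emph{least action principle} in the following form. If $u$ is supported in $V$ and leaves no unstable site in $V$, then every sequence of legal topplings in $V$ has odometer at most $u$. Indeed, at the first toppling that would exceed $u$, the site has received no more walks than under $u$, so it is not unstable. It follows that the order of legal topplings does not affect the outcome (the \emph{Abelian property}), and that adding walks increases the odometer. Stabilization of a finite set ends almost surely.

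We reveal a coin only when its site holds exactly one walk. Instructions not yet revealed are i.i.d. In particular, after a stabilization, the current coin is $1$ at occupied sites and is fresh at empty sites.

\subsubsection*{The stationary law}

Let $V$ be finite, and suppose that every site of $V$ holds at least one walk and that all walks are active. By~\cite{LL}, stabilizing $V$ then gives a configuration of law $\pi_V$, whatever the initial numbers of walks. The law $\pi_V$ is preserved by adding a walk at any given site and stabilizing. For disconnected $V$ we take this as the definition of $\pi_V$, which is then a product over components.

We also use standard facts on electrical networks~\cite{LP}. We have $G_V(x,x)\le 2d\operatorname{dist}(x,V^c)$. In a cube of side $\ell$ with $d\ge2$, both $G_V(x,x)$ and the effective resistance between two sites are at most $C\log\ell$.

\subsubsection*{Avalanches in infinite volume}

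Let $\eta\in\{0,1\}^{\Z^d}$ be a sleeping configuration, and let $\xi$ be a finite collection of $|\xi|$ added walks. Their avalanche \emph{stays in} $B_R$ if no site outside $B_R$ topples. This event depends only on the configuration and the instructions in $B_{R+1}$. Almost surely, the avalanche is finite if and only if it stays in some $B_R$.

Let $a^\xi$ be the sub-Markov kernel which gives the final configuration on the event that the avalanche is finite. Define $a^\xi_R$ in the same way with the event that it stays in $B_R$. For one walk added at the origin, let
\[
\varphi(\eta)=\Pb(\text{the avalanche is finite}\mid\eta),\qquad
\varphi_R(\eta)=\Pb(\text{it stays in }B_R\mid\eta).
\]
Write $\theta_x\eta=\eta(x+\cdot)$. With positive probability, an added walk follows any prescribed self-avoiding path and the walks it wakes fall asleep again at once. Hence
\begin{equation}\label{eq:allsites}
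\varphi(\theta_x\eta)<1\text{ for some }x\quad\Longrightarrow\quad\varphi(\theta_x\eta)<1\text{ for all }x .
\end{equation}

Let $g_R(\eta)$ and $\rho(\eta)$ be the upper limits, as $L\to\infty$, of the averages over $x\in B_L$ of $\varphi_R(\theta_x\eta)$ and of $\eta(x)$. Set $g=\sup_R g_R$. These functions are unchanged by translations and by modifications of $\eta$ at finitely many sites. Under a translation-invariant law, the ergodic theorem identifies $g_R$, $g$ and $\rho$ with the conditional expectations of $\varphi_R$, $\varphi$ and $\eta(0)$ given the invariant $\sigma$-field. The main part of Theorem~\ref{thm:infinite} is that $g=1$ almost surely.

\section{Single-site identity}\label{sec:identity}

Fix a finite set $V$ and a site $y\in V$, and let $\eta$ have law $\pi_V$. When $\eta(y)=1$, the \emph{wave} at $y$ is defined as follows. Make the walk at $y$ jump, then stabilize $V\setminus\{y\}$, freezing the walks which arrive at $y$. Let $\NN$ be the event that $\eta(y)=1$ and that no walk arrives at $y$. On $\NN$, let $\eta^*$ be the resulting configuration, so that $\eta^*(y)=0$.

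\begin{lemma}\label{lem:balance}
For every $\omega\in\{0,1\}^V$ with $\omega(y)=0$,
\[
q\,\Pb(\NN,\ \eta^*=\omega)=p\,\pi_V(\omega).
\]
\end{lemma}

\begin{proof}
Start from one active walk per site and stabilize $V\setminus\{y\}$. Then proceed in rounds. In each round, stop if $y$ is not unstable, and otherwise topple $y$ once and stabilize $V\setminus\{y\}$. For $\omega'$ with $\omega'(y)=1$, let $w(\omega')$ be the expected number of rounds which start with the numbers of walks given by $\omega'$. The coin at $y$ is fresh at the start of each round, so $\pi_V(\omega')=p\,w(\omega')$.

The number of walks at $y$ is initially positive and decreases by at most one per round. Hence $y$ ends empty only after a round which starts with one walk at $y$, in which the coin is $0$ and no walk comes back. This gives
\[
\pi_V(\omega)=q\sum_{\omega'}w(\omega')\,\Pb(\NN,\ \eta^*=\omega\mid\eta=\omega'),
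\]
and the lemma follows by substituting $w=\pi_V/p$.
\end{proof}

Now fix $\Gamma\subseteq V\setminus\{y\}$ and a function $f:\{0,1\}^V\to[0,1]$. For a sleeping configuration $\omega$ and added walks $\xi$, set
\[
\Psi(\omega,\xi)=\E\big[f(\text{final configuration});\ \text{no site of $\Gamma$ topples}\big].
\]
Walks added outside $V$ are discarded. Let $M(\xi)=\E\,\Psi(\eta,\xi)$, and let $\WW$ be the event that the wave at $y$ topples a site of $\Gamma$.

\begin{proposition}\label{prop:identity}
For $\omega(y)=0$, let $\omega^+$ be $\omega$ with a sleeping walk at $y$, and put
\[
D(\omega)=\Psi(\omega^+,\xi)-\frac1{2d}\sum_{z\sim y}\Psi(\omega,\xi+\delta_z).
\]
Then
\begin{equation}\label{eq:identity}
M(\xi+\delta_y)-\frac1{2d}\sum_{z\sim y}M(\xi+\delta_z)=q\,\E\big[D(\eta^*);\ \NN\cap\WW\big].
\end{equation}
\end{proposition}

\begin{proof}
We compare two systems. In the first, the extra walk is added at $y$. In the second, it is added at a uniform neighbor of $y$. By the Abelian property, the addition of $\xi$ can be postponed.

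Suppose that $\eta(y)=0$. In the first system, the walk falls asleep at $y$ with probability $p$. Otherwise it jumps, and we recover the second system. These configurations contribute $p\,\E[D(\eta);\ \eta(y)=0]$ to the left side of~\eqref{eq:identity}. By Lemma~\ref{lem:balance}, this equals $q\,\E[D(\eta^*);\ \NN]$.

Suppose that $\eta(y)=1$. In the first system, topple $y$ once, which is legal. The two systems now differ only in the current coin at $y$, which is fresh in the first and equal to $1$ in the second. Stabilize $V\setminus\{y\}$ in both, using the same instructions. This step has the law of the wave at $y$. If it topples a site of $\Gamma$, both systems contribute zero. If a walk arrives at $y$, then $y$ must topple whatever its coin, and the two systems have the same future in law. In the remaining case $\NN\setminus\WW$, the second system is in state $(\eta^*)^+$. The first one is in the same state with probability $p$, and otherwise the walk at $y$ jumps. So these configurations contribute $-q\,\E[D(\eta^*);\ \NN\setminus\WW]$. Adding the two contributions gives~\eqref{eq:identity}.
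\end{proof}

Take $f=1$ and $\xi=0$, and let $v(y)=1-M(\delta_y)$ be the probability that a walk added at $y$ causes a toppling in $\Gamma$. Then $D(\omega)$ is the probability that a walk added to $\omega$ at a uniform neighbor of $y$ causes a toppling in $\Gamma$, and
\begin{equation}\label{eq:subharmonic}
\frac1{2d}\sum_{z\sim y}v(z)-v(y)=q\,\E\big[D(\eta^*);\ \NN\cap\WW\big]\ge0 .
\end{equation}
Thus $v$ is subharmonic in $V\setminus\Gamma$. Up to the factor $q$, its Laplacian is the probability of a two-arm event: a wave reaches $\Gamma$ without returning to $y$, and the next avalanche reaches $\Gamma$ too.

\section{Moving the added walks}\label{sec:eigen}

From now on $\mu$ is a bulk limit along a sequence $(V_n,W_n)$. Finite systems are translated so that the uniformly chosen site of $W_n$ is the origin. In this section we prove the following.

\begin{proposition}\label{prop:eigen}
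For every finite collection $\xi$ of added walks, the measure $\mu a^\xi$ has density $g^{|\xi|}$ with respect to $\mu$.
\end{proposition}

\subsubsection*{Long waves return}

In the $n$-th system, take $y=0$ and $\Gamma=V_n\setminus B_R$. Let $\nu_{n,R}$ be the law of $\eta^*$ restricted to the event $\NN\cap\WW$. By Lemma~\ref{lem:balance}, it is $p/q$ times the law of $\eta$ on $\{\eta(0)=0\}$, minus the contribution of the waves which stay in $B_R$. The latter is local, so $\nu_{n,R}$ converges weakly to a measure $\nu_R\le(p/q)\mu$. As $R\to\infty$, the measures $\nu_R$ decrease to a measure $\nu$.

\begin{lemma}\label{lem:return}
We have $\nu=0$.
\end{lemma}

\begin{proof}
We first treat the event $\{g<1\}$. Let $n\to\infty$ in~\eqref{eq:subharmonic}. At each fixed site, $v$ converges to the probability under $\mu$ that the avalanche from that site does not stay in $B_R$. As $R\to\infty$, this tends to $\int(1-\varphi)\dd\mu$, which does not depend on the site. So the left side of~\eqref{eq:subharmonic} tends to zero. On the right side, $D(\omega)$ is at least
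\[
D_\infty(\omega)=\frac1{2d}\sum_{z\sim0}\big(1-\varphi(\theta_z\omega)\big).
\]
Hence $\int D_\infty\dd\nu=0$. By the ergodic theorem and~\eqref{eq:allsites}, $D_\infty>0$ holds $\mu$-almost everywhere on $\{g<1\}$. Since $\nu\le(p/q)\mu$, we get $\nu(g<1)=0$.

We turn to $\{g=1\}$. Add a walk at the origin in the $n$-th system. The final configuration is again stationary. One way for the avalanche to leave $B_R$ is that the origin is occupied, its first toppling starts a wave which satisfies $\NN\cap\WW$, and the remaining walk falls asleep. The final configuration is then $(\eta^*)^+$. Let $\nu^+$ be the image of $\nu$ under $\omega\mapsto\omega^+$. Letting $n\to\infty$ and then $R\to\infty$, we obtain
\[
p\,\nu^+\le\mu-\mu a^{\delta_0}.
\]
Finite avalanches do not change $g$, so
\[
\mu a^{\delta_0}(g=1)=\int_{\{g=1\}}\varphi\dd\mu=\int_{\{g=1\}}g\dd\mu=\mu(g=1).
\]
Therefore $\nu(g=1)=\nu^+(g=1)=0$.
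\end{proof}

\subsubsection*{Proof of Proposition~\ref{prop:eigen}}

Fix a local function $f$ with values in $[0,1]$, a collection $\xi$ and a site $y$. Apply~\eqref{eq:identity} in the $n$-th system with $\Gamma=V_n\setminus B_R$, for large $R$. Since $|D|\le1$, letting $n\to\infty$ gives
\[
\Big|\mu a_R^{\xi+\delta_y}(f)-\frac1{2d}\sum_{z\sim y}\mu a_R^{\xi+\delta_z}(f)\Big|\le\nu_{R-\|y\|_\infty}\big(\{0,1\}^{\Z^d}\big).
\]
By Lemma~\ref{lem:return}, the right side vanishes as $R\to\infty$. So $y\mapsto\mu a^{\xi+\delta_y}(f)$ is bounded and harmonic on $\Z^d$, hence constant. Moving the walks one at a time, we see that $\mu a^\xi(f)$ depends on $\xi$ only through $k=|\xi|$.

To identify its value, take $\xi=\delta_{x_1}+\dots+\delta_{x_k}$, where the boxes $x_i+B_{r+1}$ are disjoint from each other and from the set of sites on which $f$ depends. Consider the $k$ avalanches obtained by adding each walk alone, with the same instructions. If the $i$-th one stays in $x_i+B_r$ for every $i$, then the avalanche of $\xi$ is their union and leaves $f$ unchanged. These $k$ events are independent given $\eta$. Conversely, if the avalanche of $\xi$ is finite, so are the $k$ individual ones. Hence
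\[
0\le\mu a^\xi(f)-\int f(\eta)\prod_{i=1}^k\varphi_r(\theta_{x_i}\eta)\dd\mu\le k\int(\varphi-\varphi_r)\dd\mu .
\]
Average over $x_1,\dots,x_k\in B_L$. As $L\to\infty$, the proportion of tuples violating the disjointness condition tends to zero, and the average of the first integral tends to $\int fg_r^k\dd\mu$. Letting $r\to\infty$ gives $\mu a^\xi(f)=\int fg^k\dd\mu$, as claimed.

\section{Block estimates}\label{sec:blocks}

Throughout this section, $Q$ is a cube of side $\ell\ge3$, $\Lambda$ is the concentric cube of side $\ell-2$, and $\partial Q=Q\setminus\Lambda$. Translates of $Q$ are called \emph{blocks}. We write $N_A$ for the number of walks in a set $A$.

\subsubsection*{Cutting out a block}

The first estimate compares the bulk with the stationary law of one block, at a cost of surface order.

\begin{proposition}\label{prop:cut}
For every event $E\subseteq\{0,1\}^\Lambda$,
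\[
\mu(E)^2\le e^{C\ell^{d-1}\log\ell}\,\pi_\Lambda(E).
\]
\end{proposition}

\begin{proof}
We first remove a single site. We claim that, if $x\in V$ and $F\ge0$ depends only on $V\setminus\{x\}$, then
\begin{equation}\label{eq:onesite}
\pi_V(F)\le2\,G_V(x,x)\,\pi_{V\setminus\{x\}}(F).
\end{equation}
Stabilize $V\setminus\{x\}$ starting from one active walk per site, together with the walks sent by the first $j$ jump instructions at $x$. Call the result $\omega_j$, and let $r_j$ be the number of walks which arrive at $x$. For each $j$, the configuration $\omega_j$ has law $\pi_{V\setminus\{x\}}$.

Now stabilize $V$ starting from one active walk per site and $t$ more walks at $x$. Let $u_t$ be the odometer, and $j(t)=u_t(x)$. The final configuration has law $\pi_V$ and agrees with $\omega_{j(t)}$ off $x$. The number of walks left at $x$ is $1+t+r_{j(t)}-j(t)\in\{0,1\}$. So $j(\cdot)$, which is non-decreasing, takes each value at most twice, and
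\[
\sum_{t=1}^TF(\omega_{j(t)})\le2\sum_{j=0}^{j(T)}F(\omega_j).
\]
Let $P$ be the transition matrix of the walk killed outside $V$. Conservation of walks and the law of large numbers for the instructions give $(I-P)u_T=T\delta_x+o(\|u_T\|)+O(1)$ almost surely. Thus $j(T)/T\to G_V(x,x)$. Taking expectations, for every $\epsilon>0$,
\[
T\,\pi_V(F)\le2\big(G_V(x,x)+\epsilon\big)T\,\pi_{V\setminus\{x\}}(F)+o(T),
\]
which proves~\eqref{eq:onesite}.

Tile $\Z^d$ by blocks. Number the $m$ blocks contained in $W_n$ so that consecutive ones are adjacent. Select $k\ge2$ of them, and use~\eqref{eq:onesite} to remove the sites of their boundaries from $V_n$, one at a time and in the order of the blocks.

The very first site costs a factor at most $2G_n$, where $G_n=\max_xG_{V_n}(x,x)$. The first site of any other selected block costs at most $C\ell s$, where $s$ is the difference between its number and that of the previous selected block. These $k-1$ differences add up to at most $m$, so their product is at most $e(m/k)^k$. Each remaining site costs at most $C\ell$. After the removal, the interiors of the selected blocks are separate components. So the probability that the translate of $E$ occurs in all of them is at most
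\[
CG_n\big(K\,\tfrac mk\,\pi_\Lambda(E)\big)^k,\qquad K=e^{C\ell^{d-1}\log\ell}.
\]

There are at most $(em/k)^k$ selections. Take $k=\lceil\alpha m\rceil$, where $0<\alpha<1$ and $\alpha^2>eK\pi_\Lambda(E)$. By~\eqref{eq:bulk}, the probability that $E$ occurs in at least $\alpha m$ blocks tends to zero. Averaging over the translates of the tiling gives $\mu(E)\le\alpha$. This proves the proposition, which is trivial when no such $\alpha$ exists.
\end{proof}

\begin{lemma}\label{lem:positive}
We have $g>0$ almost surely under $\mu$.
\end{lemma}

\begin{proof}
A walk added at an empty site falls asleep at once with probability $p$, so $g\ge p(1-\rho)$. On $\{\rho=1\}$, almost surely every site is occupied. By Proposition~\ref{prop:cut}, it is thus enough to show that $\pi_\Lambda(N_\Lambda=|\Lambda|)$ is negligible compared to $e^{-C\ell^{d-1}\log\ell}$.

For $d=1$, \cite[Theorem~8.4 and Proposition~8.5]{HJJ} show that deviations of $N_\Lambda/|\Lambda|$ from $\zeta_c$ by a fixed amount have exponentially small probability, and $\zeta_c<1$ by~\cite{HRR}.

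For $d\ge2$ we argue as in~\cite{ST}. Start from one active walk per site and visit the sites $x\in\Lambda$ in turn, as long as no walk has been lost. Reveal the coin at $x$. If it is $0$, move the walk until it returns to $x$ or leaves $\Lambda$. These moves are legal and use no other coin, because all other sites are occupied. Each turn loses a walk with probability $q/G_\Lambda(x,x)\ge c/\log\ell$. Hence $\pi_\Lambda(N_\Lambda=|\Lambda|)\le e^{-c\ell^d/\log\ell}$.
\end{proof}

\subsubsection*{Sealing a block}

The second estimate goes in the opposite direction. Let $H=\ell^{4d+4}$. An odometer supported in $Q$ \emph{seals} $Q$ if it has the following two properties. It sends exactly $H$ walks along each edge leaving $Q$. It leaves no unstable site in $Q$ when $H$ walks are also received along each such edge.

\begin{proposition}\label{prop:seal}
Consider any initial configuration in $Q$, with active or sleeping walks. If it has at most $y$ walks, where $y\le|\Lambda|$, then a sealing odometer exists with probability at least $\pi_\Lambda(N_\Lambda=y)\,e^{-o(\ell^d)}$. If it has at most $|Q|$ walks, then one exists with probability at least $p^{|Q|}e^{-o(\ell^d)}$. The error terms are uniform in $y$ and in the configuration.
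\end{proposition}

\begin{proof}
The event is increasing in the coins, so we may assume that all coins are i.i.d. Generate the jump instructions at $x$ by merging $2d$ independent Poisson processes of rate one, one for each direction. A \emph{local time} $t_x$ then specifies the value of the odometer at $x$.

Under a sealing odometer, the edges leaving $Q$ carry no net flow. We therefore ignore their Poisson processes until the last step. The other processes drive a continuous-time random walk on the graph $Q$, with rate one per edge. We build the odometer in four steps, and the first two use no coin.

\emph{Step 1.} Run this random walk from a corner $x_0$ until its local time at $x_0$ equals $H$. The path is closed, so its jumps do not change the numbers of walks. Let $T_x$ be the local time at $x\ne x_0$, and let $\mathcal R$ be the effective resistance between $x$ and $x_0$. Then $T_x$ is the sum of a Poisson number, of mean $H/\mathcal R$, of independent exponential variables of mean $\mathcal R$. It has mean $H$ and variance $2H\mathcal R$. For each fixed $\epsilon>0$, the event
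\begin{equation}\label{eq:flat}
\sum_{x\in\partial Q}(T_x-H)^2\le\epsilon H\ell^d
\end{equation}
has probability bounded away from zero as $\ell\to\infty$. For $d\ge2$ this follows from Markov's inequality, since $\mathcal R\le C\log\ell$. For $d=1$ there is only one non-zero term, with $\mathcal R=\ell-1$, and we use the central limit theorem.

\emph{Step 2.} We assign a capacity $\kappa(x)$ to each site. For the second statement, take $\kappa=1$. For the first one, consider the stabilization of $\Lambda$ from one active walk per site, and record how many walks arrive at each site of $\partial Q$. There are at most $(\ell^d+1)^{|\partial Q|}$ possible vectors. So some vector $b$, with $\sum_xb(x)=|\Lambda|-y$, has probability at least
\begin{equation}\label{eq:output}
\pi_\Lambda(N_\Lambda=y)\,(\ell^d+1)^{-|\partial Q|}.
\end{equation}
Take $\kappa=1$ on $\Lambda$ and $\kappa=-b$ on $\partial Q$. In both cases the total capacity is at least the number of walks.

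While some site is above its capacity, move one walk from it, following the random walk on $Q$, until it reaches a site below capacity. The numbers of walks are allowed to become negative. There are at most $2\ell^d$ such moves. By the commute time identity, each takes expected time at most $d\ell^{d+1}$. So with probability at least $1/2$, for large $\ell$, this step takes time at most $\sqrt H$. At its end, every site $x$ holds at most $\kappa(x)$ walks.

\emph{Step 3.} For the first statement, use the remaining instructions to compute the odometer which stabilizes one active walk per site of $\Lambda$, and add it to ours. With probability at least~\eqref{eq:output} it sends exactly $b$ to $\partial Q$. Then no site of $\Lambda$ is unstable, and no site of $\partial Q$ holds a positive number of walks. This step does not change the local times on $\partial Q$. For the second statement, we require instead that the final coin be $1$ at every site of $Q$. This has probability $p^{|Q|}$, independently of all jump instructions.

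\emph{Step 4.} Given the above, the numbers of jumps along the edges leaving $Q$ are independent Poisson variables. Their means are the final local times $t_x$ of their starting sites, and $|t_x-T_x|\le\sqrt H$. For $|t-H|\le H/2$,
\[
e^{-t}\,\frac{t^H}{H!}\ge c\,H^{-1/2}\,e^{-(t-H)^2/H}.
\]
On~\eqref{eq:flat}, all these variables are therefore equal to $H$ with probability at least $\exp(-C\epsilon\ell^d-C\ell^{d-1}\log\ell)$. Since $\epsilon$ is arbitrary, the proposition follows.
\end{proof}

\section{Proof of finiteness}\label{sec:finite}

In this section we prove Theorem~\ref{thm:infinite}. Suppose that $\mu(g<1)>0$. By Lemma~\ref{lem:positive}, there is $h\in(0,\infty)$ such that $e^{-h}$ lies in the support of the law of $g$. Let $\epsilon=h/100$. Since $g_r$ increases to $g$, we can fix $r$ such that
\[
\mu\big(e^{-h-\epsilon}<g_r\le g<e^{-h+\epsilon}\big)>0 .
\]
Next fix $\delta>0$ such that $\delta(4r+5)^d<\frac12(e^{-h-\epsilon}-e^{-h-2\epsilon})$. Finally, fix $\rho_0$ such that the event
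\[
A=\big\{e^{-h-\epsilon}<g_r\le g<e^{-h+\epsilon},\quad\rho_0\le\rho<\rho_0+\delta/8\big\}
\]
has positive probability. This event is invariant under translations and under finite avalanches. We keep the notation $Q$ and $\Lambda$ of \S\ref{sec:blocks}.

\subsubsection*{Dense blocks are not too rare}

Let $k=\lfloor\delta|\Lambda|\rfloor$ and $E=\{N_\Lambda\ge(\rho_0+\delta/2)|\Lambda|\}$. Let $\xi$ consist of $k$ walks at independent uniform sites $x_1,\dots,x_k$ of $\Lambda$, chosen independently of $\eta$.

For large $\ell$, the ergodic theorem shows that the following holds with probability at least $\mu(A)/2$: the configuration $\eta$ belongs to $A$, the average of $\varphi_r(\theta_x\eta)$ over $x\in\Lambda$ exceeds $e^{-h-\epsilon}$, and $N_\Lambda\ge(\rho_0-\delta/4)|\Lambda|$. Fix such an $\eta$.

Call the $i$-th addition successful if $x_i+B_{r+1}$ is contained in $\Lambda$ and disjoint from the previous such boxes, and if its avalanche stays in $x_i+B_r$. The conditions on $x_i$ exclude a proportion at most $\delta(4r+5)^d+o(1)$ of the sites. So, given that the previous additions were successful, this one is successful with probability at least $e^{-h-2\epsilon}$. If all $k$ are successful, then $N_\Lambda$ increases by $k$ and the final configuration lies in $A\cap E$.

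Applying Proposition~\ref{prop:eigen} to each value of $\xi$, we get
\[
\tfrac12\mu(A)\,e^{-(h+2\epsilon)k}\le\E\big[\mu a^\xi(A\cap E)\big]=\int_{A\cap E}g^k\dd\mu\le e^{-(h-\epsilon)k}\mu(E).
\]
Thus $\mu(E)\ge\frac12\mu(A)e^{-3\epsilon k}$. By Proposition~\ref{prop:cut}, for every large $\ell$ there is an integer $y$ such that
\begin{equation}\label{eq:dense}
y\ge(\rho_0+\delta/2)|\Lambda|\qquad\text{and}\qquad\pi_\Lambda(N_\Lambda=y)\ge e^{-7\epsilon\delta|\Lambda|}.
\end{equation}

\subsubsection*{Absorbing walks at a smaller cost}

Call a block \emph{light} if $\eta$ has at most $(\rho_0+\delta/4)|\Lambda|$ walks in it, and \emph{heavy} otherwise. The probability $\beta$ that a given block is heavy, conditionally on $A$, tends to zero as $\ell\to\infty$.

Take a large cube $Q^*$ tiled by $m$ blocks. With probability at least $\mu(A)/2$, we have $\eta\in A$ and at most $2\beta m$ of these blocks are heavy. Hence there is a deterministic set $J$ of at least $(1-2\beta)m$ blocks such that
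\[
\mu\big(A\cap\{\text{the light blocks of $Q^*$ are those of $J$}\}\big)\ge2^{-m-1}\mu(A).
\]
Let $\xi$ consist of $\lfloor\delta|\Lambda|/4\rfloor$ walks at a corner of each block of $J$. On the above event, once $\xi$ is added, each block of $J$ holds at most $y$ walks, and each other block holds at most $|Q|$.

Different blocks use independent instructions. By Proposition~\ref{prop:seal} and~\eqref{eq:dense}, all $m$ blocks can be sealed with conditional probability at least
\[
\Big(e^{-7\epsilon\delta|\Lambda|}\;p^{2\beta|Q|}\;e^{-o(\ell^d)}\Big)^m .
\]
Each site $z\notin Q^*$ adjacent to $Q^*$ has a single neighbor in $Q^*$. We further require that its first $H$ jumps go to that neighbor, and that $\sigma_z(H)=1$. There are $O(m^{1-1/d})$ such sites, so for fixed $\ell$ this has probability $e^{-o(m)}$.

Now add up the sealing odometers, and give the value $H$ to these sites $z$. Every edge leaving a block is crossed exactly $H$ times in each direction. So the resulting odometer has finite support and leaves no unstable site in $\Z^d$. By the least action principle, the avalanche of $\xi$ is finite.

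On the other hand, by Proposition~\ref{prop:eigen}, the probability that $\eta\in A$ and the avalanche of $\xi$ is finite equals
\[
\mu a^\xi(A)=\int_Ag^{|\xi|}\dd\mu\le e^{-(h-\epsilon)|\xi|}.
\]
Comparing the two bounds and letting $m\to\infty$, we find
\[
(h-\epsilon)(1-2\beta)\big\lfloor\delta|\Lambda|/4\big\rfloor\le7\epsilon\delta|\Lambda|+2\beta|Q|\log\tfrac1p+\log2+o(\ell^d).
\]
Dividing by $\delta|\Lambda|$ and letting $\ell\to\infty$ gives $(h-\epsilon)/4\le7\epsilon$. This is false for $\epsilon=h/100$.

\subsubsection*{Conclusion}

We have shown that $g=1$ almost surely. Proposition~\ref{prop:eigen} now reads $\mu a^\xi=\mu$. In particular $\mu a^\xi$ has total mass one, so avalanches are almost surely finite, and they preserve $\mu$.

It remains to show that the mean size is infinite. Add one walk at the origin, let $w(x)$ be the expected number of jumps from $x$, and suppose that $\sum_xw(x)<\infty$. Whether the $j$-th jump instruction at a site is used does not depend on its value. So the expected number of arrivals at $x$ is $\frac1{2d}\sum_{z\sim x}w(z)$. The initial and final configurations have the same law, hence
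\[
w(x)-\frac1{2d}\sum_{z\sim x}w(z)=\delta_0(x).
\]
Summing over $x$ gives $0=1$. This completes the proof of Theorem~\ref{thm:infinite}.

\section{Finite volume}\label{sec:volume}

Consider any sequence $(V_n,W_n)$ satisfying~\eqref{eq:bulk}, and any $R_n\to\infty$. Add a walk at a uniform site $U$ of $W_n$. We claim that
\begin{equation}\label{eq:tight}
\Pb\big(\text{the avalanche does not stay in }U+B_{R_n}\big)\to0 .
\end{equation}
Indeed, along a subsequence with bulk limit $\mu$, the upper limit of this probability is at most $\int(1-\varphi_R)\dd\mu$ for every $R$. By Theorem~\ref{thm:infinite}, this integral tends to zero as $R\to\infty$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By~\eqref{eq:tight} with $V_n=W_n=\{1,\dots,n\}^d$, the radius of the avalanche is tight. If the avalanche stays in $U+B_R$, its number of jumps is at most that needed to stabilize this box starting from one active walk per site and one more at the center. The latter is finite and its law does not depend on $n$.
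\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Take $R_n\to\infty$ and sets $V_n\supseteq B_{R_n}$ as in the statement, with the source at the origin. Let $W_n=B_{\lfloor R_n/2\rfloor}$. Then~\eqref{eq:bulk} holds. Let $v_n(y)$ be the probability that a walk added at $y$ causes a toppling outside $B_{R_n}$. By~\eqref{eq:tight}, the average of $v_n$ over $W_n$ tends to zero. By~\eqref{eq:subharmonic}, $v_n$ is subharmonic in $B_{R_n}$.

Fix $\epsilon>0$. Run a simple random walk from the origin for $\lfloor\epsilon R_n^2\rfloor$ steps, stopping it if it leaves $W_n$. It is stopped with probability at most $C\epsilon$. Otherwise it ends at any given site with probability at most $C(\epsilon R_n^2)^{-d/2}$. Therefore
\[
v_n(0)\le C\epsilon+C\epsilon^{-d/2}\,\frac1{|W_n|}\sum_{y\in W_n}v_n(y).
\]
Letting $n\to\infty$ and then $\epsilon\to0$ concludes the proof.
\end{proof}

\end{document}
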